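\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{{\mathsf E}}
\newcommand{\K}{{\mathsf K}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\bc}{\mathbf c}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
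\renewcommand{\Cap}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\essinf}{\operatorname*{ess\,inf}}

\title[Chebyshev asymptotics on fractal boundaries]{Asymptotics of Chebyshev polynomials and rational functions with respect to sets with fractal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical strong asymptotics of Chebyshev polynomials concern sets which are real or have piecewise smooth boundary. We prove Szeg\H o--Widom asymptotics for Chebyshev polynomials and rational functions on finite unions of quasidisks whose boundaries may be nowhere rectifiable. The roughness of the boundary enters through a local weight. For the Koch snowflake, Faber's asymptotic formula holds unchanged and the Widom factors converge, but their limit is larger than $1$. For hyperbolic polynomial Julia curves, the Widom factors are a continuous periodic function of $\log n$. We also characterize the quasidisks whose Widom factors tend to $1$.
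\end{abstract}

\maketitle

\section{Introduction}

The Chebyshev polynomial $T_n$ of a compact set $\E\subset\bbC$ is the monic polynomial of degree $n$ with the least supremum norm $\|\cdot\|_\E$. Potential theory gives its $n$-th root behavior for every nonpolar set. The finer problem is to describe $T_n$ itself and the Widom factors
\[
\cW_n=\cW_n(\E)=\|T_n\|_\E/\Cap(\E)^n\ge 1 .
\]
Put $\Omega=\overline\bbC\setminus\E$. If $\E$ is a closed Jordan region, let $\Phi:\Omega\to\{|w|>1\}$ be the conformal map with $\Phi(z)\sim z/\Cap(\E)$ at $\infty$. For an analytic boundary, Faber \cite{Fab} proved that
\begin{align}
&\lim_{n\to\infty}\frac{T_n(z)}{\Cap(\E)^n\Phi(z)^n}=1\quad\text{locally uniformly in }\Omega,\label{eq:Faber}\\
&\lim_{n\to\infty}\cW_n=1.\label{eq:one}
\end{align}
The usual proof constructs trial polynomials to obtain \eqref{eq:one}, and then \eqref{eq:Faber} follows from the maximum principle.

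Widom \cite{Wid} extended this to finite unions of $C^{2+}$ Jordan regions. Recent work treats $C^{1+}$ regions \cite{BEZ}, a piecewise Dini-smooth curve \cite{MRW}, and an analytic arc \cite{BERW}. On the real line the alternation theorem takes the place of smoothness. There, Szeg\H o--Widom asymptotics hold on regular Parreau--Widom sets with the Direct Cauchy Theorem. This is due to Christiansen, Simon, Yuditskii and Zinchenko \cite{CSYZ} for polynomials and to Eichinger, Luki\'c and Young \cite{ELY} for rational functions.

Much less is known for fractal curves. By a \emph{quasidisk} we mean the image of the closed unit disk under a quasiconformal homeomorphism of $\bbC$. Its Widom factors are bounded \cite{And,AN}; see also the discussion in \cite{CSZ4}. For the Julia set of a polynomial of degree $d$, the subsequence $T_{d^k}$ is explicit \cite{KB}. We know of no fractal curve for which the asymptotics of the full sequence have been determined. We begin with the most familiar examples.

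\begin{definition}
A quasidisk $\K$ is a \emph{snowflake} if $\partial\K$ contains an arc $\Lambda$, other than a segment, such that each of $\Lambda$ and $\partial\K$ is a finite union of at least two nonoverlapping arcs $S(\Lambda)$. Here the maps $S(z)=az+b$ are required to respect the orientation of $\partial\K$.
\end{definition}

The Koch snowflake is an example, with four and three arcs respectively.

\begin{theorem}[Snowflakes]\label{thm:snow}
For every snowflake $\K$, Faber's formula \eqref{eq:Faber} holds. The limit $\kappa(\K)=\lim_{n\to\infty}\cW_n(\K)$ exists, and $1<\kappa(\K)<\infty$.
\end{theorem}

Thus \eqref{eq:Faber} survives although \eqref{eq:one} fails. We will deduce this from a theorem which needs no self-similarity, and which we formulate for the extremal problem of \cite{ELY}.

From now on, $\E$ is a finite union of disjoint quasidisks, and $G_\E$ and $\omega_\E$ are the Green function and harmonic measure of $\Omega$. Let $D_n$ be integral divisors of degree $n$, all supported in one compact subset of $\Omega$. Let $\cL_n=\cL(D_n)$ be the space of rational functions whose polar divisor is at most $D_n$. Set
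\[
u_n(z)=\sum_{\bc}D_n(\bc)G_\E(z,\bc)\quad\text{in }\Omega,\qquad u_n=0\quad\text{on }\E .
\]
Let $B_n$ be a multivalued analytic function in $\Omega$ with $|B_n|=e^{-u_n}$, and let $\chi_n$ be its character. Multivalued functions are lifted to the universal cover, with a fixed base point over $\infty$. Their convergence is always locally uniform there.

\begin{problem}\label{prob}
Maximize $\Re(FB_n)(\infty)$ over all $F\in\cL_n$ with $\|F\|_\E\le1$.
\end{problem}

After a M\"obius transformation, this includes the Chebyshev and residual problems at any fixed point of $\Omega$. Let $F_n$ be a maximizer and put
\[
h_n=F_nB_n .
\]
The maximum principle gives $|h_n|\le1$, that is, $|F_n|\le e^{u_n}$. In the polynomial case all poles are at $\infty$, $F_n$ is a multiple of $T_n$, and $h_n(\infty)=1/\cW_n$.

To parametrize the boundary, let $\Psi$ be a conformal map of a circular domain $\Omega_0$ onto $\Omega$ which fixes $\infty$. Extend it to a quasiconformal homeomorphism of the sphere. For each boundary circle $|w-a|=b$ of $\Omega_0$, write
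\[
\psi(\z)=\Psi(a+be^{-i\z}).
\]
Real $\z$ correspond to $\partial\E$, and small positive $\Im\z$ to points of $\Omega$. We identify $\partial\E$ with the disjoint union $\bbT$ of the parameter circles $\bbR/2\pi\bbZ$. Harmonic measure is then comparable to Lebesgue measure on $\bbT$, and ``almost every'' refers to these measures.

\begin{definition}
An open arc $\Gamma\subset\partial\E$ is \emph{flat} if
\[
y\,\psi''(t+iy)/\psi'(t+iy)\to0\quad\text{in measure on $\Gamma$ as }y\downarrow0 .
\]
It is \emph{wiggly} if there is $\beta>0$ such that, for $x\in\Gamma$ and $0<r<\beta$, the set $\partial\E\cap B(x,r)$ lies in no strip of width $\beta r$. The same terms apply to a whole boundary curve.
\end{definition}

Rectifiable arcs are flat, and so are asymptotically conformal ones. The second notion is the uniform wiggliness of Bishop and Jones \cite{BJ}. Flatness gives the exact range of \eqref{eq:one}.

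\begin{theorem}\label{thm:iff}
Let $\E$ be a quasidisk. Then $\cW_n\to1$ if and only if $\partial\E$ is flat. If $\partial\E$ is wiggly, then $\liminf\cW_n>1$.
\end{theorem}

Let $\rho$ be a weight on $\partial\E$ with $\log\rho\in L^\infty$, and let $\chi$ be a character. The \emph{Widom maximizer} $W(\cdot\,;\chi,\rho)$ maximizes $\Re f(\infty)$ among bounded analytic functions $f$ in $\Omega$ with character $\chi$ and $|f|\le\rho$ almost everywhere on $\partial\E$. Widom's theorem for smooth regions states that $h_n-W(\cdot\,;\chi_n,1)\to0$.

On a rough boundary the constant $1$ must be replaced by the value of a local extremal problem. For $R\ge2$, large $n$ and $t\in\bbT$, put $z=\psi(t+iR/n)$ and $\Delta=B(z,R\dist(z,\E))$, and define
\begin{equation}\label{eq:weight}
\rho_{n,R}(t)=\sup\bigl\{|g(z)|e^{-u_n(z)}:\ g\text{ is analytic and }|g|\le e^{u_n}\text{ in }\Delta\bigr\}.
\end{equation}
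For fixed $R$, the disk $\Delta$ meets $\partial\E$ in a set of harmonic measure $O(1/n)$.

\begin{theorem}[Szeg\H o--Widom asymptotics]\label{thm:SW}
Assume that
\begin{equation}\label{eq:hyp}
\text{almost every point of $\partial\E$ lies on a flat arc or on a wiggly arc.}
\end{equation}
Then, for every compact subset $X$ of the universal cover of $\Omega$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup_X\bigl|F_nB_n-W(\cdot\,;\chi_n,\rho_{n,R})\bigr|=0 .
\]
\end{theorem}

\begin{corollary}[Ratio asymptotics]\label{cor:ratio}
If a quasidisk $\E$ satisfies \eqref{eq:hyp}, then $T_{n+1}/(\Phi T_n)\to\Cap(\E)$ locally uniformly in $\Omega$. Moreover, $\cW_{n'}/\cW_n\to1$ whenever $n\to\infty$ and $n'/n\to1$.
\end{corollary}

The last assertion is false for general quasidisks; see Example~\ref{ex:jump}.

Self-similarity removes the dependence of the weight on $n$. A \emph{chart} from $\E$ to another set $\E'$ is a univalent map $S$ on a neighborhood $U$ of a point of $\partial\E$ such that $S^{-1}(\E')=U\cap\E$. An open arc of $\partial\E$ is \emph{modeled on} $\K$ if there is a chart from $\E$ to $\K$ at each of its points.

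\begin{theorem}\label{thm:explicit}
Assume that almost every point of $\partial\E$ lies on an arc which is flat or is modeled on one of the snowflakes $\K_1,\dots,\K_l$. Let $\kappa=1$ on the flat arcs and $\kappa=\kappa(\K_i)$ on the arcs modeled on $\K_i$. Then
\[
\lim_{n\to\infty}\bigl(F_nB_n-W(\cdot\,;\chi_n,1/\kappa)\bigr)=0 .
\]
\end{theorem}

So $\kappa(\K)$ is a local conformal invariant: it depends neither on the rest of the set nor on the poles. Widom expected a law of this form, with the constant $2$, for components which are smooth arcs, and there it is false \cite{TY,BERW}.

As an example, let $\E$ be an equilateral triangle with one side replaced by an outward Koch arc $\Lambda$, and let $\kappa_0$ be the constant of the Koch snowflake. Then
\[
\cW_n\to\kappa_0^{\,\omega_\E(\Lambda,\infty)},\qquad
\frac{|T_n(z)|}{\Cap(\E)^n|\Phi(z)|^n}\to\kappa_0^{\,\omega_\E(\Lambda,\infty)-\omega_\E(\Lambda,z)} .
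\]
In particular, \eqref{eq:Faber} fails for this Jordan region.

On polynomial Julia sets, harmonic measure scales by powers of a single number. This changes the form of the answer.

\begin{theorem}[Julia sets]\label{thm:Julia}
Let $f$ be a hyperbolic polynomial of degree $d\ge2$ whose Julia set is a Jordan curve other than a circle, and let $\K$ be its filled Julia set. Then \eqref{eq:Faber} holds for $\K$. There is a continuous function $p:\bbR/\bbZ\to(1,\infty)$ such that $\cW_n(\K)=p(\log_dn)$ for every $n\ge1$.
\end{theorem}

This applies to $z^2+c$ for every $c\ne0$ inside the main cardioid. We do not compute $\kappa(\K)$ or $p$, and we do not treat components without interior.

The proofs construct no nearly extremal trial functions. Section~\ref{sec:dual} estimates the solution of the dual problem. Section~\ref{sec:SW} shows that duality can be localized, because the harmonic measures on the two sides of a wiggly curve are mutually singular. This use of singularity goes back to the construction of Dirichlet algebras by Browder and Wermer \cite{BW}. Section~\ref{sec:self} treats self-similar boundaries.

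\section{Properties of the dual extremal measures}\label{sec:dual}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\E$ and on the compact set containing the poles. We write $\bbC_+$ for the upper half-plane. For $s,t\in\bbT$, let $|s-t|$ be the arc distance if they lie on the same circle, and $\pi$ otherwise. Let $\E^y$ be the union of $\E$ and the collars $\{\psi(t+iy'):0\le y'\le y\}$, and put $\Omega^y=\overline\bbC\setminus\E^y$. Fix a small $y_0>0$, so that the collars of height $y_0$ are disjoint and contain no poles.

The Green functions reflect across $\partial\Omega_0$ and have positive normal derivatives there. Hence there are functions $\vartheta_n$ such that, for $s,t$ on the same circle and $0\le y\le y_0$,
\begin{equation}\label{eq:un}
u_n(\psi(s+iy))=\vartheta_n(t)\,y\,\bigl(1+O(|s-t|+y)\bigr),\qquad cn\le\vartheta_n\le Cn .
\end{equation}

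We use the standard distortion theory of quasiconformal maps \cite[Chapter 3]{AIM}. There is $\gamma\in(0,1]$ such that both $f=\Psi$ and $f=\Psi^{-1}$ satisfy
\begin{equation}\label{eq:qs}
\frac{|f(w_1)-f(w_0)|}{|f(w_2)-f(w_0)|}\le C\max(\tau^\gamma,\tau^{1/\gamma}),\qquad \tau=\frac{|w_1-w_0|}{|w_2-w_0|}.
\end{equation}
\emph{Rescaling at} $(t,\ell)$ means passing to the coordinate
\[
\xi=\frac{z-\psi(t)}{\psi(t+\ell)-\psi(t)} .
\]
Let $\psi_{t,\ell}(\z)$ be the coordinate of $\psi(t+\ell\z)$. By \eqref{eq:qs}, for small $\ell$ the coordinate $\xi$ of a boundary point $\psi(s)$ satisfies
\begin{equation}\label{eq:far}
1+|\xi|\ge c\,(1+|s-t|/\ell)^\gamma .
\end{equation}

If $\ell_j\to0$, a subsequence of $\psi_{t_j,\ell_j}$ converges locally uniformly to a quasiconformal homeomorphism $\psi_\infty$ of $\bbC$ which is conformal in $\bbC_+$. The inverse maps converge as well. We call $\psi_\infty$ a \emph{tangent map}. The rescaled sets $\E$ converge locally to $\E_\infty=\psi_\infty(\bbC\setminus\bbC_+)$.

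Suppose that the $t_j$ stay in a compact subset of the union of the wiggly arcs. Then wiggliness passes to the limit, so $\partial\E_\infty$ has a tangent at no finite point.

We call a sequence $(t_j,n_j)$ with $n_j\to\infty$ \emph{flat} if $\psi_{t_j,1/n_j}$ tends to the identity in $\bbC_+$. By Koebe's theorem $y\psi''/\psi'$ is bounded, so on a flat arc it tends to $0$ in $L^1$. Fubini's theorem and compactness then show that $\psi_{t,1/n}|_{\bbC_+}$ tends to the identity in measure, as a function of $t$ on the union of the flat arcs.

The first lemma provides localized elements of $\cL_n$. For polynomials, bounds of this kind follow from the kernels of Dzjadyk and Belyi \cite{ABD}. We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} instead: if $V$ is subharmonic in $\bbC$ and $z\in\bbC$, the equation $\bar\partial v=\phi$ has a solution with
\[
\int|v|^2e^{-2V}(1+|\xi-z|^2)^{-2}\,dA\le\int|\phi|^2e^{-2V}\,dA ,
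\]
whenever the right-hand side is finite.

\begin{lemma}\label{lem:peak}
There is $A\ge1$ such that, for all large $n$ and all $t\in\bbT$, some $Q\in\cL_n$ satisfies
\[
Q(\psi(t+iA/n))=1,\qquad |Q(\psi(s))|\le C(1+n|s-t|)^{-2}\quad(s\in\bbT).
\]
\end{lemma}

\begin{proof}
Fix an integer $N\ge2/\gamma$, and split $D_n$ into $N$ integral divisors of degree at least $\lfloor n/N\rfloor$. Let $D$ be one of them, $u$ its Green potential, and $\Pi$ a polynomial whose zero divisor is the finite part of $D$. Rescale at $(t,1/n)$ and put $z=\psi_{t,1/n}(iA)$.

By \eqref{eq:un} and \eqref{eq:qs}, there are $c,C$ and an integer $q$, all independent of $A$, such that for large $n$:
\begin{enumerate}
\item[(a)] $|z|\le CA^q$, $B(z,c)\subset\Omega$, and $u(z)\ge cA$;
\item[(b)] $u\le C$ on $B(\xi,2c(1+|\xi|)^{-q})$ for every $\xi\in\E$.
\end{enumerate}
The function $V=u+\log|\Pi|$ is subharmonic in $\bbC$, harmonic off $\E$, and equal to $\deg D\,\log|\xi|+O(1)$ near $\infty$. Choose $f$ analytic in $B(z,c)$ with $|f|=e^V$, and a smooth cutoff $\theta$ supported in this disk and equal to $1$ on $B(z,c/2)$. Solve $\bar\partial v=f\,\bar\partial\theta/(\xi-z)$ by H\"ormander's theorem. Then $P=\theta f-(\xi-z)v$ is entire, $P(z)=f(z)$, and
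\[
\int|P|^2e^{-2V}(1+|\xi-z|^2)^{-3}\,dA\le C .
\]
So $P$ is a polynomial of degree at most $\deg D+1$. The function $F=P/\Pi$ satisfies $|F(z)|\ge e^{cA}$. By (b) and the mean value inequality, with $M=q+4$,
\[
|F(\xi)|\le CA^{3q}(1+|\xi|)^{M-1},\qquad \xi\in\E\cup B(0,c).
\]

Let $F_0$ be the Taylor polynomial of $F$ at $0$ of degree $M-1$. Its coefficients are $O(A^{3q})$, so we can fix $A$ so large that $|F(z)-F_0(z)|\ge1$. Now $(F-F_0)/\xi^M$ belongs to $\cL(D)$, is bounded away from zero at $z$, and is $O(1/(1+|\xi|))$ on $\E$. Multiply the $N$ functions obtained in this way, normalize at $z$, and use \eqref{eq:far}.
\end{proof}

By the Hahn--Banach theorem there is a complex measure $\nu_n$ on $\partial\E$ with
\begin{equation}\label{eq:dual}
\|\nu_n\|=h_n(\infty),\qquad \int F\,d\nu_n=(FB_n)(\infty)\quad(F\in\cL_n).
\end{equation}
Write $\cC\nu(z)=\int(z-\xi)^{-1}d\nu(\xi)$. For $F\in\cL_n$, the function $\xi\mapsto(F(z)-F(\xi))/(z-\xi)$ lies in $\cL_n$, and its product with $B_n$ vanishes at $\infty$. Therefore
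\begin{equation}\label{eq:commute}
F\,\cC\nu_n=\cC(F\nu_n)\quad\text{in }\Omega .
\end{equation}
Choosing $F$ so that $FB_n$ does not vanish at a given point, we see that $\cC\nu_n/B_n$ is analytic in $\Omega$ and asymptotic to $1/z$ at $\infty$. In the collars, define
\[
k_n(\z)=\frac{\cC\nu_n(\psi(\z))\,\psi'(\z)}{2\pi i\,B_n(\psi(\z))}.
\]
If $f$ is bounded and analytic in $\Omega^y$ with character $\chi_n$, the residue theorem gives
\begin{equation}\label{eq:residue}
|f(\infty)|\le\int_\bbT|f(\psi(t+iy))|\,|k_n(t+iy)|\,dt .
\end{equation}

We will compare $k_n$ with the Poisson averages
\[
N_n(t,y)=\int_\bbT P_y(t,s)\,d|\nu_n|(s),\qquad P_y(t,s)=\frac{y}{\pi(y^2+|s-t|^2)} .
\]
By \eqref{eq:dual},
\begin{equation}\label{eq:mass}
\int_\bbT N_n(t,y)\,dt\le(1+Cy)\,h_n(\infty).
\end{equation}

\begin{lemma}\label{lem:majorant}
For large $n$, the function $|k_n|$ has a harmonic majorant $U_n$ in the strips $A/n<\Im\z<y_0$ such that
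\[
U_n(t+iy)\le CN_n(t,y),\qquad 2A/n\le y<y_0 .
\]
\end{lemma}

\begin{proof}
Let $z=\psi(t+iA/n)$. Then $|B_n(z)|\ge c$, and $|\psi'(t+iA/n)|\le Cn\dist(z,\E)$ by Koebe's theorem. Applying \eqref{eq:commute} to the function $Q$ of Lemma~\ref{lem:peak}, we get
\[
|k_n(t+iA/n)|\le Cn\int|Q|\,d|\nu_n|\le CN_n(t,A/n).
\]
Let $a$ be the center of one of the boundary circles of $\Omega_0$. The function
\[
|(\cC\nu_n/B_n)(\Psi(w))\,\Psi'(w)\,(w-a)|
\]
is subharmonic in $\Omega_0$, including $\infty$, and comparable to $|k_n|$ in the collars. Let $U_n$ be a constant multiple of its least harmonic majorant in $\Psi^{-1}(\Omega^{A/n})$. These circular domains are uniformly smooth. Hence their Poisson kernels, at the point with parameter $t+iy$, are at most $CP_y(t,s)$. It remains to use $\int P_y(t,s)P_{A/n}(s,s')\,ds\le CP_y(t,s')$.
\end{proof}

\section{Szeg\H o--Widom asymptotics}\label{sec:SW}

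\subsection{A local duality inequality}

Call the functions $g$ in \eqref{eq:weight} \emph{admissible}. The weight $\rho_{n,R}$ is upper semicontinuous by Montel's theorem. Since $1$ and $F_n$ are admissible,
\begin{equation}\label{eq:primal}
e^{-CR}\le\rho_{n,R}(t)\le1,\qquad |h_n(\psi(t+iR/n))|\le\rho_{n,R}(t).
\end{equation}

Let $(t_j,n_j)$ be flat, rescale at $(t_j,1/n_j)$, and put $\lambda_j=\vartheta_{n_j}(t_j)/n_j$. By \eqref{eq:un}, $u_{n_j}(\xi)-\lambda_j\max(\Im\xi,0)\to0$ locally uniformly in $\bbC$. Thus, for fixed $R$, there are constants $c_j\to1$ such that
\begin{equation}\label{eq:exp}
g_j(\xi)=c_je^{-i\lambda_j\xi}
\end{equation}
is admissible, and its value in \eqref{eq:weight} tends to $1$. In particular, $\rho_{n,R}\to1$ in measure on the flat arcs.

The next proposition is the main step. Its constant is asymptotically $1$, although admissible functions are defined only on a very small disk.

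\begin{proposition}\label{prop:local}
Let $J$ be a compact subset of the union of the wiggly arcs, and let $\e>0$. For all sufficiently large $R$ the following holds. If $n_j\to\infty$, and either all $t_j$ lie in $J$ or $(t_j,n_j)$ is flat, then
\begin{equation}\label{eq:local}
\rho_{n,R}(t)\,|k_n(t+iR/n)|\le(1+\e)\,N_n(t,R/n)
\end{equation}
for $(t,n)=(t_j,n_j)$ and all large $j$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $R_j\to\infty$ and, for each $j$, a sequence of one of the two types along which \eqref{eq:local} fails with $R=R_j$. We may assume that the type does not depend on $j$. From the $j$-th sequence select one term $(t_j,n_j)$, with $n_j$ as large as is needed below. In particular, we arrange that $\ell_j=R_j/n_j\to0$.

In the wiggly case, let $g_j$ be admissible with value at least $(1-1/j)\rho_{n_j,R_j}(t_j)$. In the flat case, take $g_j$ of the form \eqref{eq:exp} with value at least $1-1/j$.

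Rescale at $(t_j,\ell_j)$. Along a subsequence, $\psi_j=\psi_{t_j,\ell_j}$ converges to a tangent map $\psi_\infty$. The disks on which the $g_j$ are defined exhaust $\bbC$. In the flat case we may arrange that $\psi_\infty$ is the identity on $\bbC_+$ and that $g_j\to0$ in the open lower half-plane. Indeed, in the present coordinate the exponent in \eqref{eq:exp} is $-i\lambda_jR_j(1+o(1))\xi$.

Put $N_j=N_{n_j}(t_j,\ell_j)$, and let $\tilde\nu_j$ be the image of $\nu_{n_j}/(\ell_jN_j)$ in the rescaled plane. Define
\[
H_j(\z)=\frac1{2\pi i}(g_j\,\cC\tilde\nu_j)(\psi_j(\z))\,\psi_j'(\z)
=(g_jB_{n_j})(\psi_j(\z))\,\frac{k_{n_j}(t_j+\ell_j\z)}{N_j}.
\]
The failure of \eqref{eq:local} gives
\begin{equation}\label{eq:contra}
\liminf_{j\to\infty}|H_j(i)|\ge1+\e .
\end{equation}

\emph{Step 1: compactness.} We pass to subsequences without comment. The measures $|\tilde\nu_j|$, pulled back by $\psi_j$, converge vaguely to a measure $\mu$ on $\bbR$. By the definition of $N_j$,
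\begin{equation}\label{eq:mu}
\int\frac{d\mu(s)}{\pi(1+s^2)}\le1 .
\end{equation}

Let $y_j=A/R_j$. By Lemma~\ref{lem:majorant}, $|H_j|$ is dominated by a positive harmonic function in the strip $y_j<\Im\z<y_0/\ell_j$ whose value at $i$ is at most $C$. So $H_j\to H$ in $\bbC_+$, and $|H|$ has a harmonic majorant. Thus $H$ lies in the conformally invariant Hardy space $H^1$ and is the Poisson integral of its boundary values.

The majorants also bound the integrals of $|H_j(s+iy)|$ over bounded $s$-intervals, uniformly for $y_j\le y\le1$. For $\theta\in C_c^\infty(\bbR)$ we have
\[
\partial_y\int\theta(s)H_j(s+iy)\,ds=-i\int\theta'(s)H_j(s+iy)\,ds,
\]
so these integrals are uniformly Lipschitz in $y$. It follows that
\begin{equation}\label{eq:vague}
H_j(s+iy_j)\,ds\to H(s)\,ds\quad\text{vaguely}.
\end{equation}

We claim that $\cC\tilde\nu_j$ is bounded in $L^{3/2}_{\rm loc}(\bbC)$. Let $b=\psi_\infty(i)$ and fix an integer $q\ge2/\gamma$. By \eqref{eq:far}, the measures $(\xi-b)^{-q}\tilde\nu_j$ have bounded total variation, so their Cauchy transforms are bounded in $L^{3/2}_{\rm loc}$. The difference
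\[
\cC\tilde\nu_j(z)-(z-b)^q\,\cC\bigl((\xi-b)^{-q}\tilde\nu_j\bigr)(z)
\]
is the Taylor polynomial of $\cC\tilde\nu_j$ at $b$ of degree $q-1$. Its coefficients are bounded, because Lemma~\ref{lem:majorant} and $|B_{n_j}|\le1$ show that $\cC\tilde\nu_j$ is bounded near $b$. This proves the claim.

\emph{Step 2: Stokes' theorem.} Let $\E_j$ be the rescaled set $\E^{A/n_j}$, and let $f\in C_c^\infty(\bbC)$. Since $\bar\partial\,\cC\tilde\nu_j=\pi\tilde\nu_j$, for large $j$ we have
\[
\frac1{2\pi i}\int_{\partial\E_j}fg_j\,\cC\tilde\nu_j\,dz
=\int fg_j\,d\tilde\nu_j+\frac1\pi\int_{\E_j}g_j\,\cC\tilde\nu_j\,\bar\partial f\,dA .
\]
Up to sign, the left side is $\int f(\psi_j(s+iy_j))H_j(s+iy_j)\,ds$. Wherever $g_j$ is defined, we have $|g_j|\le1$ on the support of $\tilde\nu_j$ and $|g_j|\le e^{CA}$ on $\E_j$. By \eqref{eq:vague} and H\"older's inequality,
\begin{equation}\label{eq:test}
\Bigl|\int(f\circ\psi_\infty)H\,ds\Bigr|\le\int|f\circ\psi_\infty|\,d\mu+C'\|\bar\partial f\|_{L^3(\E_\infty)},
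\end{equation}
where $C'$ depends on $f$ only through a disk containing its support.

\emph{Step 3: $|H|\,ds\le d\mu$.} In the flat case, $g_j1_{\E_j}\to0$ boundedly and almost everywhere. So \eqref{eq:test} holds without its last term, and the assertion follows.

In the wiggly case, $\partial\E_\infty\cup\{\infty\}$ is a Jordan curve with no finite tangent point. By the theorem of Bishop, Carleson, Garnett and Jones \cite{BCGJ}, the harmonic measures on the two sides of a Jordan curve are mutually singular if its tangent points have zero length. Hence there is a Borel set $Z\subset\bbR$ of full Lebesgue measure such that $\psi_\infty(Z)$ has zero harmonic measure for the interior of $\E_\infty$.

Let $X\subset Z$ be compact. By Fatou's theorem, every closed null subset of the circle is a peak set for the disk algebra \cite[Chapter 6]{Hof}. So there is a function $p$, continuous on $\E_\infty\cup\{\infty\}$ and analytic in the interior, with $p=1$ on $\psi_\infty(X)$ and $|p|<1$ elsewhere. By Walsh's approximation theorem, each power $p^m$ is a uniform limit on $\E_\infty$ of polynomials $r$ in $1/(z-b)$.

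Fix $\theta\in C_c^\infty(\bbC\setminus\{b\})$ with $\theta=1$ near $\psi_\infty(X)$, and apply \eqref{eq:test} to $f=\theta r$. Let $r\to p^m$, and then let $m\to\infty$. The last term tends to $0$, and we obtain $|\int_XH\,ds|\le\mu(X)$. By regularity this holds for all bounded Borel subsets of $Z$, which proves the assertion.

Finally, the Poisson representation of $H$ and \eqref{eq:mu} give $|H(i)|\le1$. This contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Comparison with the Widom maximizer}

We recall the facts we need about finitely connected domains; see \cite{Wid,CSYZ}. Characters form a compact torus, which we write additively. The unweighted maximizer $W(\cdot\,;\chi)=W(\cdot\,;\chi,1)$ is unique, and $W(\infty;\chi)$ is positive and continuous in $\chi$. Let $f_j$ be analytic functions with characters $\chi_j$ and $|f_j|\le1$. Montel's theorem then gives
\begin{equation}\label{eq:stable}
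f_j(\infty)/W(\infty;\chi_j)\to1\quad\Longrightarrow\quad f_j-W(\cdot\,;\chi_j)\to0 .
\end{equation}
In the same way, $W(\cdot\,;\chi)$ depends continuously on $\chi$.

Let $O_\rho$ be the outer function with boundary modulus $\rho$ and $O_\rho(\infty)>0$, and let $\chi_\rho$ be its character. Then
\begin{equation}\label{eq:factor}
W(\cdot\,;\chi,\rho)=O_\rho\,W(\cdot\,;\chi-\chi_\rho).
\end{equation}
The quantities $\log O_\rho(z)$ and $\chi_\rho$ are integrals of $\log\rho$ against continuous kernels on $\bbT$. The corresponding kernels for $\Omega^y$ converge uniformly to these as $y\to0$.

We call $(h,\chi,\rho)$ an \emph{$R$-limit} if, along some subsequence, $h_n\to h$, $\chi_n\to\chi$, and $\log\rho_{n,R}\to\log\rho$ weak-$*$ in $L^\infty(\bbT)$. By \eqref{eq:primal}, every subsequence has a further subsequence which produces an $R$-limit. Note that $\rho=1$ on the flat arcs.

\begin{proposition}\label{prop:limit}
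Assume \eqref{eq:hyp}. There are numbers $\e_R\to0$ such that, for large $R$, every $R$-limit satisfies
\[
|h|\le|O_\rho|\quad\text{in }\Omega,\qquad W(\infty;\chi,\rho)\le(1+\e_R)\,h(\infty).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:primal}, $|h_n|$ is bounded in $\Omega^{R/n}$ by the modulus of the outer function with boundary modulus $\rho_{n,R}$. The first inequality follows in the limit.

Fix $\e>0$. Choose a compact subset $J$ of the union of the wiggly arcs which omits at most $\e$ of its Lebesgue measure. Let $R\ge2A$ be large enough for Proposition~\ref{prop:local}, and let $Z_n\subset\bbT$ be the set where \eqref{eq:local} fails. For large $n$ it is disjoint from $J$. Its intersection with the flat arcs has measure tending to $0$, since otherwise we could select a flat sequence from these sets. So $\limsup|Z_n|\le\e$.

Let $C\ge1$ be the constant of Lemma~\ref{lem:majorant}, which does not depend on $R$. Put $\tilde\rho_n=\rho_{n,R}/C$ on $Z_n$ and $\tilde\rho_n=\rho_{n,R}$ elsewhere. Then
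\[
\tilde\rho_n(t)\,|k_n(t+iR/n)|\le(1+\e)N_n(t,R/n)\quad\text{for every }t\in\bbT.
\]
Let $O_n$ be the outer function in $\Omega^{R/n}$ with boundary modulus $\tilde\rho_n$, and let $\tilde\chi_n$ be its character. Apply \eqref{eq:residue} to $O_nW(\cdot\,;\chi_n-\tilde\chi_n)$ and use \eqref{eq:mass}. This gives
\[
O_n(\infty)\,W(\infty;\chi_n-\tilde\chi_n)\le(1+\e)(1+CR/n)\,h_n(\infty).
\]
Along a subsequence, $\log\tilde\rho_n\to\log\tilde\rho$ weak-$*$, where $\|\log\tilde\rho-\log\rho\|_1\le\e\log C$. Therefore $W(\infty;\chi,\tilde\rho)\le(1+\e)h(\infty)$. By \eqref{eq:factor}, the ratio $W(\infty;\chi,\tilde\rho)/W(\infty;\chi,\rho)$ tends to $1$ as $\e\to0$, uniformly in $\chi$ and $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SW}]
Along a subsequence which produces an $R$-limit, \eqref{eq:factor} shows that
\[
h_n-W(\cdot\,;\chi_n,\rho_{n,R})\to O_\rho\bigl(h/O_\rho-W(\cdot\,;\chi-\chi_\rho)\bigr).
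\]
We have $|O_\rho|\le1$. By Proposition~\ref{prop:limit} and \eqref{eq:stable}, the second factor tends to $0$ on $X$ as $R\to\infty$, uniformly over all $R$-limits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
Here $W(\cdot\,;\chi,\rho)=O_\rho$. Let $n'/n\to1$, and pass to a subsequence with $h_n\to h$ and $h_{n'}\to\tilde h$. Fix $R$ and pass to an $R$-limit along the indices $n$. On the disks in \eqref{eq:weight}, $u_{n'}-u_n\to0$ uniformly. Hence $|h_{n'}|\le(1+o(1))\rho_{n,R}$ on $\partial\Omega^{R/n}$, and $|\tilde h|\le|O_\rho|$.

Letting $R\to\infty$ in Proposition~\ref{prop:limit} gives $\tilde h(\infty)\le h(\infty)$, and equality holds by symmetry. Thus $h/O_\rho$ and $\tilde h/O_\rho$ are bounded by $1$, and their values at $\infty$ are at least $1/(1+\e_R)$. Both therefore tend to $1$ locally uniformly as $R\to\infty$. So $h=\tilde h$, and this function has no zeros. Both assertions follow.
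\end{proof}

We will twice use the following identity \cite{KB,CSZ4}: for a polynomial $f$ of degree $d$,
\begin{equation}\label{eq:preimage}
\cW_{nd}(f^{-1}(\E))=\cW_n(\E).
\end{equation}

\begin{example}\label{ex:jump}
Let $q_j=2^j$ and $f_j(z)=z^{q_j}+1/5$. Let $\K_j$ be the set of points with bounded orbit under the successive maps $f_{j+1},f_{j+2},\dots$. Each $f_j$ is a composition of maps $z^2+c$ with $|c|\le1/5$, so $\K_0$ is a quasidisk \cite{Bru}. All $\K_j$ have capacity $1$, and they converge to the closed unit disk.

Put $d_j=q_1\cdots q_j$. By \eqref{eq:preimage}, $\cW_{d_j}(\K_0)=\cW_1(\K_j)\to1$. On the other hand, $\K_{j-1}$ has $q_j$-fold rotational symmetry, so its Chebyshev polynomial of degree $q_j-1$ is a monomial. Hence
\[
\cW_{d_j-d_{j-1}}(\K_0)=\max_{w\in\K_j}|w-1/5|^{1-1/q_j}\to6/5 .
\]
Since $d_{j-1}/d_j\to0$, the last assertion of Corollary~\ref{cor:ratio} fails for $\K_0$.
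\end{example}

\subsection{Widom factors which tend to one}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
If $\partial\E$ is flat, every $R$-limit has $\rho=1$, and Proposition~\ref{prop:limit} gives $\cW_n\to1$.

For the other assertions, take $\Psi=\Phi^{-1}$. Suppose that $\cW_{n_j}\to1$ and $n_j\ell_j\to\lambda>0$. Since $|h_{n_j}|\le1$ and $h_{n_j}(\infty)\to1$, we have $h_{n_j}(\psi(t+i\ell_j))\to1$ in $L^2(dt)$. Choose $t_j$ at which these values tend to $1$. Rescale at $(t_j,\ell_j)$ and pass to a tangent map.

By the maximum principle, $h_{n_j}\circ\psi_{t_j,\ell_j}\to1$ in $\bbC_+$. Since $|F_{n_j}|\le e^{u_{n_j}}$, a subsequence of the rescaled polynomials converges to an entire function $g_\lambda$. After multiplication by a unimodular constant,
\begin{equation}\label{eq:entire}
g_\lambda(\psi_\infty(\z))=e^{-i\lambda\z}\quad(\z\in\bbC_+),\qquad|g_\lambda|\le1\quad\text{on }\E_\infty .
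\end{equation}
Thus $\partial\E_\infty\subset\{|g_\lambda|=1\}$ contains an analytic arc. This is impossible if $\partial\E$ is wiggly, which proves the last assertion.

Now suppose that $\cW_n\to1$ but $\partial\E$ is not flat. There are $\e>0$ and $\ell_j\to0$ such that $\ell_j|(\psi''/\psi')(t+i\ell_j)|\ge\e$ on a set of measure at least $\e$. In this set choose $t_j$ which is suitable for both degrees $\lfloor1/\ell_j\rfloor$ and $\lfloor\sqrt2/\ell_j\rfloor$. We obtain a tangent map which is not affine, together with \eqref{eq:entire} for $\lambda=1$ and $\lambda=\sqrt2$.

Then $g_{\sqrt2}'/g_{\sqrt2}=\sqrt2\,g_1'/g_1$. Both logarithmic derivatives have integer residues, so $g_1$ has no zeros. Hence $g_1=e^{-i\varphi}$, where $\varphi$ is entire and equals $\psi_\infty^{-1}$ off $\E_\infty$. On $\E_\infty$ we have $\Im\varphi\le0$. So $\varphi$ takes every value in $\bbC_+$ exactly once. By Picard's theorem it is affine, which is a contradiction.
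\end{proof}

\section{Self-similar boundaries}\label{sec:self}

\subsection{Scaling of harmonic measure on snowflakes}

A chart $S$ at $\psi(t)$ induces a map $\sigma_S=\psi^{-1}\circ S\circ\psi$ on the upper half of a disk centered at $t$. The two maps $\psi$ here belong to the source and the target of $S$. By reflection, $\sigma_S$ is univalent in the whole disk, and it is real and increasing on the diameter. Thus $\sigma_S'$ measures how $S$ scales harmonic measure, and Koebe's distortion theorem applies to it.

The boundary of a snowflake is wiggly, since every small disk centered on it contains a copy of $\Lambda$ of comparable size. The next lemma shows that such copies occur everywhere with almost any prescribed harmonic measure. Its first step is a linearization argument of a kind familiar from rigidity theory; compare \cite{Sul}.

\begin{lemma}\label{lem:copies}
Let $\K$ be a snowflake. All but finitely many points $\psi(t)\in\partial\K$ have a neighborhood $U$ with the following property. For every $\delta>0$ there is $L$ such that, for all $s\in\bbT$ and $0<\lambda<1/L$, some chart $S:U\to\bbC$ from $\K$ to itself satisfies
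\[
|\log(\sigma_S'(t)/\lambda)|\le\delta,\qquad|\sigma_S(t)-s|\le L\lambda .
\]
Moreover, $\diam S(U)\to0$ as $\lambda\to0$, uniformly in $s$.
\end{lemma}

\begin{proof}
Repeated subdivision of $\partial\K$ produces a family $\cS$ of similarities which map $\Lambda$ onto subarcs of $\partial\K$. We include in $\cS$ the identity and all compositions of the contractions which subdivide $\Lambda$. Let $\Lambda^\circ=\psi(I)$ be $\Lambda$ without its endpoints.

For $x\in\Lambda^\circ$, let $U_x$ be the disk about $x$ whose radius is $c$ times the distance from $x$ to the endpoints of $\Lambda$. For small $c$, the three-point condition for quasicircles shows that $S(U_x)$ meets $\partial\K$ only in $S(\Lambda^\circ)$, for every $S\in\cS$. Thus $\partial\K$ and $S^{-1}(\partial\K)$ agree in $U_x$ and have the same orientation. Their winding numbers therefore agree in $U_x$, so $S$ is a chart on $U_x$. After composing with the inverse of one fixed element of $\cS$, it is enough to prove the lemma for $t\in I$.

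By Koebe's theorem, the functions $\log\sigma_S'$, $S\in\cS$, are uniformly Lipschitz on compact subsets of $I$. By \eqref{eq:qs}, nested arcs of comparable diameter have comparable harmonic measure. Hence
\begin{equation}\label{eq:compar}
\sigma_S'(t)\asymp|\sigma_S(I)|\quad\text{locally uniformly in $t\in I$},
\end{equation}
and one subdivision decreases $|\sigma_S(I)|$ by at most a fixed factor.

Let $\Sigma$ be the semigroup of maps $\sigma_S$, where $S$ is a composition of the contractions of $\Lambda$ and $S(\Lambda)\subset\Lambda^\circ$. Each $\sigma\in\Sigma$ has a fixed point $p_\sigma\in I$ which attracts $I$. By \eqref{eq:compar}, its multiplier $\lambda_\sigma=\sigma'(p_\sigma)$ is less than $1$. The Koenigs map $\phi_\sigma$ is real analytic and increasing on $I$, and
\begin{equation}\label{eq:Koenigs}
\phi_\sigma\circ\sigma=\lambda_\sigma\phi_\sigma,\qquad
\lambda_\sigma^{-a}(\sigma^a)'\to\phi_\sigma'>0\quad\text{locally uniformly as }a\to\infty .
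\end{equation}

\emph{Step 1: the multipliers generate a dense subgroup of $(0,\infty)$.} Suppose that they lie in a discrete group $M$. Choose $\sigma_1,\sigma_2\in\Sigma$ with different fixed points. Put $\phi=\phi_{\sigma_1}$ and $\hat\sigma=\phi\circ\sigma\circ\phi^{-1}$ for $\sigma\in\Sigma$. Then $\hat\sigma_1$ is a dilation about $0$.

The fixed point of $\sigma_1^a\sigma$ tends to $p_{\sigma_1}$ as $a\to\infty$. By \eqref{eq:Koenigs}, its multiplier divided by $\lambda_{\sigma_1}^a$ tends to $\hat\sigma'(0)$. So $\hat\sigma'(0)\in M$ for every $\sigma\in\Sigma$. By the chain rule, $\hat\sigma_2'$ takes values in $M$ at the points $\lambda_{\sigma_1}^a\hat\sigma_2(0)$, which are distinct and tend to $0$. Since $\hat\sigma_2'$ is analytic, it is constant. Thus $\hat\sigma_1$ and $\hat\sigma_2$ are affine contractions with different fixed points.

The map $Z=\psi\circ\phi^{-1}$ is conformal in the upper half of a convex neighborhood of the segment joining these fixed points. It conjugates $\hat\sigma_1$ and $\hat\sigma_2$ to similarities, so the differential $(Z''/Z')\,d\z$ is invariant under both maps. Invariance under $\hat\sigma_1$ extends the differential to $\bbC_+$, where it is invariant under the group they generate. This group contains a nontrivial translation, namely their commutator. Conjugating by $\hat\sigma_1$ produces arbitrarily short translations. So $Z''/Z'$ is constant, and it is zero by dilation invariance. Then $Z$ is affine, and $\Lambda$ contains a segment. That segment contains a copy of $\Lambda$, which is a contradiction.

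\emph{Step 2: the choice of $S$.} By Step 1 there are $\sigma_1,\dots,\sigma_r\in\Sigma$ such that the numbers $l_i=-\log\lambda_{\sigma_i}$ generate a $\delta/2$-dense subgroup of $\bbR$. For any $a_0$, the sums $\sum a_il_i$ with integers $a_i\ge a_0$ are then $\delta/2$-dense in some half-line $[T,\infty)$.

By \eqref{eq:Koenigs}, we can fix $a_0$ so large that, for all $S_0\in\cS$ and all $a_i\ge a_0$,
\[
\Bigl|\log(\sigma_{S_0}\sigma_1^{a_1}\cdots\sigma_r^{a_r})'(t)-\log\sigma_{S_0}'(p_{\sigma_1})+\sum_ia_il_i-b_t\Bigr|\le\delta/2 .
\]
Here $b_t=\log\phi_{\sigma_r}'(t)+\sum_{i<r}\log\phi'_{\sigma_i}(p_{\sigma_{i+1}})$.

Given $s$ and a small $\lambda$, choose $S_0$ with $\psi(s)\in S_0(\Lambda)$ and $L_1\lambda\le|\sigma_{S_0}(I)|\le CL_1\lambda$. If $L_1$ is a large enough constant, \eqref{eq:compar} gives $\log(\sigma_{S_0}'(p_{\sigma_1})/\lambda)+b_t\ge T$. Approximate this number within $\delta/2$ by a sum $\sum a_il_i$. The similarity which induces $\sigma_{S_0}\sigma_1^{a_1}\cdots\sigma_r^{a_r}$ has the required properties on $U=U_{\psi(t)}$.
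\end{proof}

\subsection{Limits of the local weights}

We now compare the solutions of two different extremal problems. The argument is related to the proofs of uniform ergodic theorems for linearly repetitive patterns \cite{DL}.

\begin{proposition}\label{prop:compare}
Consider Problem~\ref{prob} on two sets $\E_1$ and $\E_2$, each with its own poles. Let $\Gamma_i\subset\partial\E_i$ be arcs modeled on the same snowflake $\K$. Let $\rho$ be the weight in an $R$-limit for $\E_1$, and let $h$ be a limit point of the functions $h_n$ for $\E_2$. Then
\[
\esssup_{\Gamma_2}|h|\le\essinf_{\Gamma_1}\rho .
\]
\end{proposition}

\begin{proof}
Objects with index $m$ belong to $\E_1$, and $m$ runs through the subsequence defining $\rho$. Objects with index $n$ belong to $\E_2$, and $n$ runs through the subsequence defining $h$. We write $\psi_1,\psi_2$ for the two parametrizations.

Let $t\in\Gamma_1$ be a Lebesgue point of $\log\rho$, and let $S_1$ be a chart from $\E_1$ to $\K$ at $\psi_1(t)$. Discarding countably many $t$, we may assume that Lemma~\ref{lem:copies} applies at the image point. Let $I^+\subset\Gamma_2$ be a compact arc covered by one chart $S_2$ from $\K$ to $\E_2$, and let $I$ be a compact arc in its interior. Fix $\e>0$ and put $b=e^{4\e}\rho(t)$. It suffices to show that $|h|\le b+\e$ almost everywhere on $I$.

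\emph{Step 1: points where $h_n$ is small.} We claim that there is $C_0$ such that, for large $m$, for $n\ge n_0(m)$ and for $s\in I^+$,
\begin{equation}\label{eq:claim}
|h_n(\psi_2(\z))|\le b\quad\text{at some $\z$ within hyperbolic distance $C_0$ of }s+im/n .
\end{equation}
Let $\delta>0$. Apply Lemma~\ref{lem:copies} at the parameter of $S_2^{-1}(\psi_2(s))$, with a suitable $\lambda\asymp m/n$. For $n\ge n_0(m)$ we get a chart $\tilde S=S_2SS_1$ from $\E_1$ to $\E_2$ whose induced map $\sigma$ satisfies
\[
|\sigma(t)-s|\le C_\delta\frac mn,\qquad\Bigl|\log\frac{\vartheta_n(s)\,\sigma'(t)}{\vartheta_m(t)}\Bigr|\le2\delta .
\]
This chart is defined on $\psi_1(B(t,r_0))$, where $r_0$ does not depend on $\delta,m,n,s$. Put $v=u_n\circ\tilde S$. By \eqref{eq:un} and Koebe's theorem, for small $r$ and $n\ge n_0(m)$,
\[
|v-u_m|\le C(\delta+r)\,u_m\quad\text{on }\psi_1(B(t,r)),
\]
with $C$ independent of $\delta,r,m,n,s$.

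By \eqref{eq:qs}, the disk which defines $\rho_{m,R}(t')$ lies in $\psi_1(B(t',C_R/m))$. There $u_m$ is bounded in terms of $R$. So we can fix $\delta$ and $r$ so small that $|v-u_m|\le\e$ on all these disks with $|t'-t|\le r/2$, once $m$ is large. Since $|F_n\circ\tilde S|\le e^v$, the function $e^{-\e}F_n\circ\tilde S$ is admissible on each of them. Therefore $V=\log|h_n\circ\tilde S\circ\psi_1|$ satisfies
\[
V(t'+iR/m)\le\log\rho_{m,R}(t')+2\e,\qquad|t'-t|\le r/2 .
\]
Moreover, $V$ is subharmonic and nonpositive in the upper half of $B(t,r)$.

Let $p_\eta$ be the density, on the diameter, of harmonic measure at $t+i\eta$ for the upper half of $B(t,r/2)$. Since $t$ is a Lebesgue point, we can fix $\eta$ with $\int p_\eta\log\rho<\log\rho(t)+\e$. Translate the half-disk by $iR/m$. For large $m$, weak-$*$ convergence gives
\[
V(t+i\eta+iR/m)\le2\e+\int p_\eta\log\rho_{m,R}\le\log b .
\]
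By Koebe's theorem, $\z=\sigma(t+i\eta+iR/m)$ satisfies $\Im\z\asymp m/n$ and $|\z-s|=O(m/n)$. The constants do not depend on $m,n,s$, so \eqref{eq:claim} follows.

\emph{Step 2: the maximum principle.} Let $\cH$ be the family of all subsequential limits in $\bbC_+$ of the functions $h_n(\psi_2(s_n+\z/n))$ with $s_n\in I$. Put
\[
M(y)=\sup\{|f(x+iy)|:f\in\cH,\ x\in\bbR\}.
\]
The functions in $\cH$ are bounded by $1$. Hence $M(y)$ decreases to a limit $M_\infty$ as $y\to\infty$.

Choose $f_m\in\cH$ and $x_m\in\bbR$ with $|f_m(x_m+im)|\to M_\infty$. Every limit of the functions $f_m(x_m+m\z)$ is bounded by $M_\infty$ and has this modulus at $i$, so it is constant. By \eqref{eq:claim}, for large $m$ each of these functions has modulus at most $b$ somewhere within hyperbolic distance $C_0$ of $i$. Thus $M_\infty\le b$.

Fix $y$ with $M(y)<b+\e$. For large $n$, we then have $|h_n(\psi_2(s+iy/n))|\le b+\e$ for all $s\in I$. By the two-constants theorem, $|h|\le b+\e$ almost everywhere on $I$.
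\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:snow}]
Let $h$ and $\tilde h$ be limit points of $(h_n)$. Given a large $R$, complete $h$ to an $R$-limit with weight $\rho$. Propositions~\ref{prop:compare} and~\ref{prop:limit}, with $\E_1=\E_2=\K$, give
\[
\sup_\Omega|\tilde h|\le\essinf\rho\le O_\rho(\infty)\le(1+\e_R)\,h(\infty).
\]
Hence $h(\infty)>0$ and $\sup_\Omega|\tilde h|\le h(\infty)$. Taking $\tilde h=h$ shows that every limit point is constant. Exchanging $h$ and $\tilde h$ shows that all these constants agree. So $h_n$ converges to a positive constant $1/\kappa(\K)$. This gives $\cW_n\to\kappa(\K)$ and \eqref{eq:Faber}. Finally, $\kappa(\K)>1$ by Theorem~\ref{thm:iff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Arcs modeled on a snowflake are locally wiggly, so \eqref{eq:hyp} holds. Let $h_n\to h$ and $\chi_n\to\chi$ along a subsequence, and let $\Gamma$ be an arc modeled on $\K_i$.

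Apply Proposition~\ref{prop:compare} with the polynomial problem on $\E_1=\K_i$ and with $\E_2=\E$. As in the preceding proof, we get $|h|\le(1+\e_R)/\kappa(\K_i)$ on $\Gamma$ for every large $R$. Hence $|h|\le1/\kappa$ almost everywhere on $\partial\E$. Applied with another snowflake in place of $\E$, this also shows that $\kappa$ does not depend on the choice of the model.

Now complete $(h,\chi)$ to an $R$-limit, and exchange the roles of the two sets. This gives $\rho\ge1/\kappa(\K_i)$ on $\Gamma$. Since $\rho=1$ on the flat arcs, $\rho\ge1/\kappa$ almost everywhere. By Proposition~\ref{prop:limit},
\[
h(\infty)\le W(\infty;\chi,1/\kappa)\le W(\infty;\chi,\rho)\le(1+\e_R)\,h(\infty).
\]
Let $R\to\infty$. By uniqueness, $h=W(\cdot\,;\chi,1/\kappa)$, and this is the limit of $W(\cdot\,;\chi_n,1/\kappa)$ along the same subsequence.
\end{proof}

\subsection{Julia sets}

\begin{proof}[Proof of Theorem~\ref{thm:Julia}]
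We use standard facts about hyperbolic polynomials \cite{CG}. The set $\K$ is a quasidisk. After an affine conjugation $f$ is monic, and $\Psi=\Phi^{-1}$ satisfies $\Psi(w^d)=f(\Psi(w))$. There is $r>0$ such that all inverse branches of all iterates $f^k$ are univalent on $B(x,2r)$ for every $x\in\partial\K$. They contract $B(x,r)$ uniformly as $k\to\infty$.

We first show that $\partial\K$ is wiggly. Otherwise there are $x_j\in\partial\K$ and $r_j\to0$ such that $\partial\K\cap B(x_j,r_j)$ lies in a strip of width $r_j/j$. Choose $k_j$ with $|(f^{k_j})'(x_j)|\,r_j\asymp1$. By Koebe's theorem, a subsequence of the corresponding inverse branches converges after rescaling to a univalent map which sends an arc of $\partial\K$ into a line. So $\partial\K$ contains an analytic arc. Then $\Psi$ continues analytically across an arc of the unit circle, with values in $\K$ on the inner side. The identity $\Psi(w^{d^k})=f^k(\Psi(w))$ continues it to $\bbC\setminus\{0\}$, with values in $\K$ for $|w|\le1$. This continuation is entire and has a simple pole at $\infty$. Hence $\K$ is a disk, contrary to the hypothesis.

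Each inverse branch $S$ of $f^k$ on $B(x,r)$ is a chart from $\K$ to itself with $\sigma_S'=d^{-k}$. The $d^k$ points $S(x)$ are equally spaced in $\bbT$. So the conclusion of Lemma~\ref{lem:copies} holds for those $\lambda$ which are within a factor $e^{\delta}$ of a power of $d$.

In the proof of Proposition~\ref{prop:compare}, take $\E_1=\E_2=\K$, all poles at $\infty$, and $S_1=S_2=\mathrm{id}$. Then $\vartheta_n=n$, and the lemma is used only for $\lambda=m/n$. So that proof applies whenever $\log_dm$ and $\log_dn$ converge modulo $1$ to the same point $\theta$. The proof of Theorem~\ref{thm:snow} now gives a number $p(\theta)>1$ such that
\[
h_n\to1/p(\theta)\quad\text{whenever $n\to\infty$ and }\log_dn\to\theta\pmod1 .
\]
Every subsequence has a further subsequence of this kind, so \eqref{eq:Faber} holds.

If $\theta_j\to\theta$, choose $n_j\ge j$ with $\log_dn_j$ within $1/j$ of $\theta_j$ modulo $1$ and $|\cW_{n_j}-p(\theta_j)|<1/j$. Then $\cW_{n_j}\to p(\theta)$, so $p$ is continuous. Finally, \eqref{eq:preimage} gives $\cW_n=\cW_{nd^k}$ for every $k$. Letting $k\to\infty$, we obtain $\cW_n=p(\log_dn)$.
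\end{proof}

\end{document}
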